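\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\ET}{\mathbf E_{\mathcal T}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}

\title{Dispersive estimates for the low-density expansion of the\\ Kolmogorov--Sinai entropy of the hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By quantifying the dispersion caused by convex collisions, we determine the sum of the positive Lyapunov exponents, that is the Kolmogorov--Sinai entropy, of a dilute hard-sphere gas in equilibrium. In every dimension $d\geq2$, the entropy per collision at reduced density $\eps$ is $(d-1)|\log\eps|+B_d+o(1)$. The error is uniform in the volume, from the Boltzmann--Grad scaling to the thermodynamic limit. This proves the expansion predicted by van Beijeren, Dorfman, Posch and Dellago (1997), whose leading term goes back to Krylov. The constant $B_d$, for which only approximations were available, is identified in terms of the determinant of an explicit operator on a random tree. We also prove that the graph of collisions converges locally to this tree, with no restriction to short times.
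\end{abstract}

\section{Introduction}

Krylov \cite{Kry} attributed the relaxation of a gas to the instability of collisions between convex bodies. The total strength of this instability is measured by the Kolmogorov--Sinai entropy. In this paper we compute it for a dilute gas, up to an error $o(1)$ per collision.

We consider $N$ elastic spheres of unit mass and diameter $\eps$ on the torus $(\R/L\mathbb Z)^d$, $d\geq2$. The unit of length is chosen so that
\begin{equation}\label{eq:scaling}
N\eps^{d-1}=L^d .
\end{equation}
Then the mean free path is of order one, and $\eps$ equals the reduced density $N\eps^d/L^d$. We assume $L\geq1$. The case $L=1$ is the Boltzmann--Grad scaling, while $L\to\infty$ at fixed $\eps$ is the thermodynamic limit. Under the Gibbs measure $\PP$, the positions are uniform subject to exclusion, and the velocities are independent with density $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. The collision frequencies of kinetic theory are
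\[
\nu(v)=\int_{\R^d\times\mathbb S^{d-1}}((v-v_*)\cdot\omega)_-\,M(v_*)\ud v_*\ud\omega,\qquad \bar\nu=\int\nu M\ud v .
\]
Let $\lambda_1,\dots,\lambda_{2dN}$ be the Lyapunov exponents of the flow and put $h=\EE\sum_i\max(\lambda_i,0)$. By the Pesin formula for billiards, $h$ is the Kolmogorov--Sinai entropy, see \cite{Ch97,Ch00}. Our proofs use only its definition through the exponents.

A beam reflected by a sphere widens by a factor of order $1/\eps$ in $d-1$ directions during one free flight. This suggests the expansion
\begin{equation}\label{eq:main}
\frac hN=\frac{\bar\nu}{2}\Bigl((d-1)|\log\eps|+B_d+o(1)\Bigr),\qquad\eps\to0,
\end{equation}
which was derived formally and tested numerically in \cite{BDPD}. The constant $B_d$ has been a difficulty even at the formal level. A collision acts strongly on only $d-1$ of the $2d$ position coordinates of the pair. The other coordinates retain a memory of arbitrarily distant collisions, and this memory survives as $\eps\to0$. Successive approximations to $B_d$ are given in \cite{BDPD,dW,dWB}.

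We prove \eqref{eq:main}, uniformly in $L\geq1$, and identify $B_d$ (Theorem~\ref{thm:main}). Its non-trivial part is the logarithmic determinant, per vertex, of the Hessian of the action of a random tree of colliding point particles.

A related use of convexity is made by Matthies and Winter \cite[Section~2.1]{MW}, who sharpened the recollision estimates of Lutsko and T\'oth \cite{LT} for the Lorentz gas. For a point moving between two balls, a flight converts transversal velocity into displacement, and a collision converts displacement back into transversal velocity. They combine the two inequalities to gain a large factor from each long flight, and they treat short flights separately. Two similar steps appear in matrix form in the evolution \eqref{eq:twostep} of wave fronts for all $N$ spheres. Its Gaussian interpretation gives a lower bound which decouples the collisions, see \eqref{eq:gain}. It allows us to extract exactly the factor $\eps^{-(d-1)}$ from each collision, with a loss only at short flights and grazing collisions. What remains is a determinant whose expression does not contain $\eps$.

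\paragraph{Related work:}
The evolution of convex wave fronts and its relation to entropy are due to Sinai \cite{Sin}. Sinai and Chernov \cite{SC} studied the entropy of hard spheres in large volumes, and Wojtkowski \cite{Woj} obtained lower bounds by a monotonicity method that we use in Lemma~\ref{lem:growth}. For the periodic Lorentz gas, which has one moving particle, the logarithmic asymptotics are due to Chernov, see \cite{Ch97}, and the constant term in the plane to Boca and Zaharescu \cite{BZ}. The rigorous results are surveyed in \cite{Ch00}. We know of no earlier proof of \eqref{eq:main} and of no exact expression for $B_d$.

Three further ideas are borrowed. The link between Kalman filters and products of symplectic matrices appears in Bougerol \cite{Bou}. Identities between instability and the Hessian of the action are known as Hill formulas \cite{BT}. The passage from local convergence of graphs to convergence of determinants follows the work of Lyons on spanning trees \cite{Lyo}.

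Lanford's theorem \cite{Lan} has been extended to long times at equilibrium in \cite{BLLS,BGS,BGSS24}, and out of equilibrium by Deng, Hani and Ma \cite{DHM}. The backward cluster of a particle is studied in \cite{APST,PS}. We need the joint law of collisions connected by paths which change their direction in time, and we give a direct proof of its convergence. It uses Lanford's estimate of collision trees and the cluster estimate of \cite{BGSS22}, both of which are reproved below.

\paragraph{Plan of paper:}
Section~\ref{sec:coll} introduces the collision graph. Subsection~\ref{ssec:disp} reduces the entropy to a determinant. Subsection~\ref{ssec:prob} bounds the probability of short flights, large clusters and cycles, and Subsection~\ref{ssec:tree} identifies the local limit of the graph. The expansion is stated precisely and proved in Section~\ref{sec:appl}.

\section{Collisions in the dilute gas}\label{sec:coll}

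Throughout, $\eps$ is small and constants do not depend on $\eps$, $N$ or $L$. The \emph{energy} of a group of particles is the sum of their squared speeds. At a collision of $i$ and $j$ we write $x_i-x_j=\eps\omega$ and $w=v_i-v_j$, with incoming velocities, so that $w\cdot\omega<0$. The outgoing velocities are $v_i-(w\cdot\omega)\omega$ and $v_j+(w\cdot\omega)\omega$.

\begin{definition}[Collision graph]\label{def:graph}
The vertices of the collision graph are the collisions $c$, with times $t_c$ and data $(w_c,\omega_c)$. Its edges $e$ are the free flights, with durations $\tau_e$ and velocities $v_e$. Each vertex has two incoming and two outgoing edges. For $\xi_c=(a_c,\alpha_c)\in\R^d\times\R$ define
\begin{equation}\label{eq:H}
\langle\xi,H\xi\rangle=\sum_{e=(c',c)}\frac{|a_c-a_{c'}-(\alpha_c-\alpha_{c'})v_e|^2}{\tau_e}.
\end{equation}
Put $g_e=(1+|v_e|^2)/\tau_e$. For $m>0$, let $H_m$ be obtained by keeping only the edges with $g_e\leq1/m$.

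The graph \emph{on $[0,t]$} consists of the $n$ collisions in this interval and their $2n$ incoming edges. An edge which begins before time $0$ is cut at time $0$, and we set $\xi_{c'}=0$ at its cut end.
\end{definition}

The form \eqref{eq:H} is the Hessian of the action $\sum_e|x_c-x_{c'}|^2/(2(t_c-t_{c'}))$ of point particles with respect to the places and times of their collisions. The term of $e$ has rank at most $d$ and is bounded by $2g_e(|\xi_c|^2+|\xi_{c'}|^2)$. Hence $0\leq H_m\leq8/m$, also on an infinite graph. We collect the standard facts that we need.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The flow is almost surely defined and preserves $\PP$. Its collisions are binary, non-grazing, and occur at distinct times without accumulation.
\item The density $\rho_k$ of $k$ positions, relative to the uniform probability, is at most $2^k$. It equals $1+O_k(\eps)$ on non-overlapping configurations.
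\item The intensity of collisions is the flux of $\PP$ through the contact surfaces. Its total mass is $N\nu_\eps/2$ with $\nu_\eps=\bar\nu+O(\eps)$. Under the normalised flux $\PP^\sharp$, the triple $(v_i,v_j,\omega)$ has density $(1+O(\eps))\bar\nu^{-1}M(v_i)M(v_j)(w\cdot\omega)_-$.
\item A perturbation $(q,p)\in\R^{dN}\times\R^{dN}$ of positions and velocities satisfies $\dot q=p$, $\dot p=0$ between collisions. At a collision $c$ of $i$ and $j$,
\begin{equation}\label{eq:lin}
q^+=R_cq^-,\qquad p^+=R_c\bigl(p^-+\eps^{-1}A_c^TA_cq^-\bigr).
\end{equation}
Here $R_c$ is the reflection exchanging the $\omega$-components of $q_i$ and $q_j$, and
\[
A_cq=|w\cdot\omega|^{1/2}\,\Pi(q_i-q_j)\in\omega^\perp,\qquad \Pi x=x-\frac{x\cdot\omega}{w\cdot\omega}\,w .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and the flux formula see \cite{CIP,Ch97}. Let $Z_k$ be the probability that $k$ independent uniform spheres do not overlap. By \eqref{eq:scaling}, $1-C\eps\leq Z_{k+1}/Z_k\leq1$ for $k<N$. On non-overlapping configurations, $\rho_k$ is $Z_{N-k}/Z_N$ times the probability that a gas of $N-k$ spheres avoids the $k$ given ones. This probability is at least $1-Ck\eps$. This gives (2), and (3) follows.

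For (4), the collision is delayed by $-(q_i-q_j)\cdot\omega/(w\cdot\omega)$, which gives $q^+$. The normal changes by $\eta=\eps^{-1}\Pi(q_i-q_j)$. This adds $-(w\cdot\eta)\omega-(w\cdot\omega)\eta$ to $p_i^+$, and the opposite vector to $p_j^+$. The reflection of this vector in $\omega^\perp$ is $|w\cdot\omega|\Pi^T\eta$, which gives $p^+$.
\end{proof}

\subsection{Dispersive estimates}\label{ssec:disp}

Fix a trajectory. Let $(Q,P)$ be the matrix solution of the linearised equations with $Q(0)=0$ and $P(0)=I$. The radius of curvature $\Sigma=QP^{-1}$ of this wave front evolves by
\begin{equation}\label{eq:twostep}
\Sigma\mapsto\Sigma+\tau I\quad\text{in a flight of duration $\tau$},\qquad
\Sigma\mapsto R_c(\Sigma^{-1}+\eps^{-1}A_c^TA_c)^{-1}R_c\quad\text{at }c .
\end{equation}
At a collision, $P$ is multiplied by $R_c(I+\eps^{-1}A_c^TA_c\Sigma)$. By induction, $P$ is invertible and $0<\Sigma(t)\leq tI$.

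The rules \eqref{eq:twostep} have a Gaussian interpretation. With the trajectory still fixed, let $Y$ be the process in $\R^{dN}$ which starts at $0$, has standard Brownian increments between collisions, and is multiplied by $R_c$ at time $t_c$. Let $\Gamma$ be the covariance matrix of the family $(A_cY(t_c-))_{0<t_c\leq t}$. It has size $(d-1)n$.

\begin{lemma}\label{lem:growth}
As $t\to\infty$ through the integers, $t^{-1}\EE\log\det(I+\eps^{-1}\Gamma)\to h$.
\end{lemma}

\begin{proof}
Consider the observations $A_cY(t_c-)+\sqrt\eps\,\zeta_c$, where the $\zeta_c$ are independent standard Gaussian vectors in $\omega_c^\perp$. The covariance of $Y$, conditional on the earlier observations, obeys \eqref{eq:twostep} and therefore equals $\Sigma$. The determinant of a Gaussian covariance matrix is the product of the successive conditional determinants. Thus
\begin{equation}\label{eq:product}
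\det(I+\eps^{-1}\Gamma)=\prod_c\det\bigl(I+\eps^{-1}A_c\Sigma(t_c-)A_c^T\bigr)=|\det P(t)| .
\end{equation}
The derivative $F_t$ of the flow is symplectic with right block column $(Q,P)$, so it factorises as
\[
F_t=\begin{pmatrix}I&\Sigma\\0&I\end{pmatrix}
\begin{pmatrix}P^{-T}&0\\0&P\end{pmatrix}
\begin{pmatrix}I&0\\G&I\end{pmatrix}.
\]
By convexity, $q\cdot p$ is non-decreasing: it grows at rate $|p|^2$ and jumps by $\eps^{-1}|A_cq|^2$. Let $t_1$ be the minimum of $1$ and the first collision time. For the initial vector $(0,u)$ we obtain $t_1|u|^2\leq Pu\cdot\Sigma Pu\leq t|Pu|^2$. The initial vector $(u,-Gu)$ has $p(t)=0$, so $q\cdot p\leq0$ just before $t_1$, that is $t_1|Gu|^2\leq u\cdot Gu$. Hence
\[
\|\Sigma\|\leq t,\qquad\|P^{-1}\|^2\leq t/t_1,\qquad\|G\|\leq1/t_1 .
\]
If $s_i$ are the singular values of $P$, then the $dN$-th exterior power of the middle factor has norm $\prod_i\max(s_i,s_i^{-1})$. Since $\det P$ is a minor of $F_t$, it follows that
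\[
0\leq\log|\det P|\leq\log\|{\wedge^{dN}}F_t\|\leq\log|\det P|+C_N\log(2t/t_1).
\]
Moreover $\log\|F_1\|\leq1+\sum_{0<t_c\leq1}\log(1+\eps^{-1}\|A_c\|^2)$, where $\|A_c\|^2=2|w_c|^2/|w_c\cdot\omega_c|$. This is integrable by Lemma~\ref{lem:basic}. By the theorems of Oseledets and Kingman, $t^{-1}\log\|{\wedge^{dN}}F_t\|$ converges almost surely and in $L^1$ to the sum of the $dN$ largest exponents. By symplectic symmetry this is the sum of the positive ones. The last display gives the same convergence for $t^{-1}\log|\det P|$.
\end{proof}

The next lemma contains the gain from long flights and computes the determinant that remains.

\begin{lemma}\label{lem:det}
In the graph on $[0,t]$, let $\tau_c^{\min}$ be the shortest duration of an edge at $c$. Then
\begin{align}
\Gamma&\geq\bigoplus_c\tfrac12|w_c\cdot\omega_c|\,\tau_c^{\min}\,I_{d-1},\label{eq:gain}\\
\det\Gamma&=\det H\;\prod_e\tau_e^{\,d}\;\prod_c|w_c\cdot\omega_c|^{d-3}.\label{eq:hill}
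\end{align}
\end{lemma}

\begin{proof}
For a collision $c$ of $i$ and $j$, put $y_c=(Y_i,Y_j)(t_c-)\in\R^{2d}$. We regard $A_c$ and $R_c$ as maps on this space. Condition on the value of the relevant component of $Y$ at the midpoint of every edge. The $y_c$ become independent. The incoming half-edges contribute at most $2/\tau_c^{\min}$ to the inverse covariance of $y_c$, and so do the outgoing ones, since $R_c$ is orthogonal. The conditional covariance of $y_c$ is therefore at least $\tau_c^{\min}/4$. As $\Pi$ is the identity on $\omega^\perp$, we have $A_cA_c^T\geq2|w_c\cdot\omega_c|$. Conditioning reduces Gaussian covariances, so \eqref{eq:gain} follows.

The increments $\Delta_e$ of $Y$ along the edges are independent, and the map $y\mapsto\Delta$ is triangular with unit diagonal. Thus $y$ has density $\prod_e(2\pi\tau_e)^{-d/2}\exp(-|\Delta_e|^2/2\tau_e)$. Use the coordinates
\begin{equation}\label{eq:coord}
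y_c=(a_c-\alpha_cv_i+b_c,\;a_c-\alpha_cv_j),\qquad b_c\in\omega_c^\perp .
\end{equation}
Then $\mathrm dy_c=|w_c\cdot\omega_c|\ud a_c\ud\alpha_c\ud b_c$ and $A_cy_c=|w_c\cdot\omega_c|^{1/2}b_c$. If $b_c=0$, then $R_cy_c$ has the same form as $y_c$, with the outgoing velocities. Consequently $\sum_e|\Delta_e|^2/\tau_e=\langle\xi,H\xi\rangle$ on $\{b=0\}$, and in particular $H>0$. Evaluating the density of $(A_cy_c)_c$ at zero gives
\[
\det(2\pi\Gamma)^{-1/2}=\prod_e(2\pi\tau_e)^{-d/2}\prod_c|w_c\cdot\omega_c|^{(3-d)/2}\;\det(H/2\pi)^{-1/2}.
\]
The powers of $2\pi$ cancel, and we obtain \eqref{eq:hill}.
\end{proof}

\subsection{Probability of collision patterns}\label{ssec:prob}

The estimates in this subsection rest on one change of variables. Let two groups of particles follow given trajectories, and translate one group by $x$. The pairs $(x,t)$ for which two specified particles, one from each group, are in incoming contact at time $t$ are parametrised by $(t,\omega)$, with
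\begin{equation}\label{eq:flux}
\mathrm dx=\eps^{d-1}(w\cdot\omega)_-\ud\omega\ud t .
\end{equation}
In a chronological list of contacts, call a contact \emph{merging} if it joins two components of the graph on the particles formed by the earlier contacts.

\begin{lemma}\label{lem:cluster}
Fix the initial states of one or two particles, with energy $E_0$. Add $r\geq1$ particles with the measure $\frac1{r!}\prod_{l=1}^r\eps^{1-d}M(v_l)\ud x_l\ud v_l$, and run the hard-sphere dynamics of this group alone. The set on which every added particle is connected to a fixed one by collisions in $[0,s]$ has measure at most $e^{E_0/4}(Cs)^r$.
\end{lemma}

\begin{proof}
Regard the fixed particles as one component. There are exactly $r$ merging collisions. For each ordered list of merging pairs, take the initial relative positions of these pairs as variables; the Jacobian is one. The velocities and the first $l-1$ variables determine the internal motion of every component until the $l$-th merger. So \eqref{eq:flux} applies to the $l$-th variable.

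At every time, the sum of $|v_i-v_j|$ over all pairs is at most $Cr^{3/2}E^{1/2}$, where $E$ is the total energy. Integrating and summing from the last merger to the first, over ordered times, gives the bound
\[
\frac{(Csr^{3/2})^r}{(r!)^2}\int E^{r/2}M^{\otimes r}\ud v_1\cdots\mathrm dv_r .
\]
Now use $E^{r/2}\leq(Cr)^{r/2}e^{E/4}$.
\end{proof}

Fix $T>0$. The \emph{backward cluster} of a particle at a given time is the set of collisions after time $0$ from which it can be reached along edges directed forward in time. A particle is \emph{$K$-bad} if its backward cluster at time $T$ has more than $K$ collisions, or involves particles with total initial energy above $K$.

\begin{corollary}\label{cor:tight}
Each of the four edges at a collision satisfies
\begin{equation}\label{eq:short}
\PP^\sharp(\tau_e<s)\leq Cs,\qquad\EE^\sharp\tau_e\leq C .
\end{equation}
Moreover, $p(K):=\sup_{\eps,L}\PP(\text{particle $1$ is $K$-bad})\to0$ as $K\to\infty$.
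\end{corollary}

\begin{proof}
During a time interval, each connected component of colliding particles moves as if it were alone. By Lemmas~\ref{lem:basic} and~\ref{lem:cluster}, a colliding pair meets a further particle within a short time $s$ with probability at most $C\sum_{r\geq1}(Cs)^r$. The pair alone can collide again only by going around the torus, which requires $|w|s\geq1/2$. Together with time reversal, this gives the first bound. The flights are finite by Poincar\'e recurrence. Those of one particle are disjoint and begin at rate $\nu_\eps$, which gives the second bound.

Divide $[0,T]$ into $J$ intervals of sufficiently small fixed length. Let $\mathcal C_l(i)$ be the component of $i$ in the $l$-th interval. By stationarity and Lemma~\ref{lem:cluster}, $\EE|\mathcal C_l(1)|^2\leq C$. For any random set $\mathcal B$ of particles defined symmetrically in the labels,
\[
\PP(\mathcal C_l(1)\cap\mathcal B\neq\emptyset)\leq\EE|\mathcal C_l(1)\cap\mathcal B|=\EE\bigl[|\mathcal C_l(1)|\mathbf 1_{1\in\mathcal B}\bigr]\leq C\,\PP(1\in\mathcal B)^{1/2}.
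\]
Let $\mathcal B_0$ consist of the particles $i$ for which the initial speed, the number of collisions in $[0,T]$, or some $|\mathcal C_l(i)|$ exceeds $K'$. Put $\mathcal B_l=\{i:\mathcal C_l(i)\cap\mathcal B_{l-1}\neq\emptyset\}$. Applying the inequality $J$ times shows that $\PP(1\in\mathcal B_J)\to0$ uniformly as $K'\to\infty$. If $1\notin\mathcal B_J$, its backward cluster involves at most $(K')^J$ particles, none of them in $\mathcal B_0$.
\end{proof}

\begin{definition}[Patterns]
A \emph{scheme} is a finite list of pairs among $k\geq2$ particles, forming a connected multigraph, in which each entry is declared \emph{real} or \emph{virtual}. A \emph{realisation} consists of initial data and times $0<t_1<t_2<\dots<T$, one for each entry, with the following property. Let the particles move freely, ignoring all overlaps, except that the $l$-th pair scatters at time $t_l$ if it is real. Then the $l$-th pair is in incoming contact at time $t_l$, for every $l$.

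If the multigraph is a tree, the initial velocities $V$, the times $t_l$ and the normals $\omega_l$ determine the realisation up to translation. The scheme with these data, up to relabelling, is a \emph{pattern} $\pi$. Patterns carry the measure
\[
\Lambda(\mathrm d\pi)=\frac1{k!}\sum_{\text{tree schemes}}M^{\otimes k}(V)\ud V\prod_{l=1}^{k-1}(w_l\cdot\omega_l)_-\ud\omega_l\ud t_l ,
\]
which does not depend on $\eps$ or $L$. A set of patterns is \emph{bounded} if $k$ and the energy are bounded on it.
\end{definition}

Scattering at fixed $\omega$ preserves $M(v)M(v_*)\ud v\ud v_*$ and $|w\cdot\omega|$. Hence $\Lambda$ can be built outward from any one flight. The velocity of that flight has weight $M$, and each contact that is reached, forward or backward in time, contributes
\begin{equation}\label{eq:outward}
|w\cdot\omega|\,M(v_*)\ud v_*\ud\omega\ud t .
\end{equation}
Here $v_*$ is the velocity of the partner on the side from which the contact is reached, and $\omega$ ranges over the corresponding hemisphere.

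An \emph{occurrence} is a realisation whose initial data are those of some of the $N$ spheres. It need not agree with their true motion. By \eqref{eq:flux} and \eqref{eq:scaling}, occurrences of patterns have intensity $N\rho^\eps\Lambda$, where $\rho^\eps=\rho_k\prod_{l<k}(1-l/N)$. For the rest of this section we work along a sequence $\eps\to0$ with $L\to L_\infty\in[1,\infty]$.

\begin{lemma}\label{lem:patterns}
\begin{enumerate}
\item $\rho^\eps\to1$ holds $\Lambda$-almost everywhere.
\item For a scheme with a cycle, the expected number of occurrences with energy below a fixed bound is $o(N)$.
\item For a bounded set $\mathcal K$ of patterns, the expected number of occurrences in $\mathcal K$ that contain a $K$-bad particle is at most $C_{\mathcal K}Np(K)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw a pattern with $\eps=0$ in $\R^d\times[0,T]$. We claim that, for almost every pattern, two particles coincide only at their prescribed contact, and never differ by a non-zero vector of $L_\infty\mathbb Z^d$. The latter condition is void if $L_\infty=\infty$.

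Join the two particles at time $t$ by the path in the tree of trajectories. Let $u_0,\dots,u_\ell$ be the velocities of its straight pieces, and $s_1,\dots,s_\ell$ the times of its corners. The difference of the positions is
\[
\sum_{l=1}^\ell(u_l-u_{l-1})(t-s_l).
\]
By \eqref{eq:outward}, each $u_l-u_{l-1}$ is almost surely non-zero, and its direction is absolutely continuous given the preceding ones. This settles $\ell=1$. For $\ell\geq2$, the displayed linear function of $(s_1,\dots,s_\ell,t)$ has rank at least two. Each level set then has dimension at most $\ell-1$ and projects to a null set of $(s_1,\dots,s_\ell)$. The claim follows.

Restoring $\eps$ moves the trajectories by at most $k\eps$. So almost every pattern has, for small $\eps$, no initial overlap and no incoming contact other than the prescribed ones. This gives (1).

For (2), integrate backward through the list of contacts, as in Lemma~\ref{lem:cluster}. At bounded energy, each merging contact contributes at most $C\eps^{d-1}$. Each other contact has a bounded number of possible times, since $L\geq1$. This gives the bound $CN$. The first non-merging contact is an additional contact within a component that is a pattern. By the previous paragraph and dominated convergence, the integral over this component tends to zero.

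For (3), let $X$ count the occurrences in $\mathcal K$ that contain particle $1$. Given one of them, a second uses some of its particles and $r\geq0$ new ones. Regard the shared particles as one component. There are then $r$ merging contacts, whose factors $C\eps^{d-1}$ compensate the density $\eps^{1-d}$ of the new particles. Thus $\EE X^2\leq C_{\mathcal K}$. The number in (3) is at most $N\EE[X\mathbf 1_{1\text{ is $K$-bad}}]$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Distribution of the neighbourhood of a collision}\label{ssec:tree}

\begin{definition}[Boltzmann tree]\label{def:tree}
The random collision graph $\mathcal T$ has a root $o$, whose incoming velocities and normal have density $\bar\nu^{-1}M(v)M(v_*)(w\cdot\omega)_-$. Its incoming edges are continued into the past, and its outgoing edges into the future. An edge with velocity $v$ lasts an exponential time of rate $\nu(v)$. It ends in a new collision, where $(v_*,\omega)$ has density $\nu(v)^{-1}|w\cdot\omega|M(v_*)$, with the conventions of \eqref{eq:outward}. The collision rule determines the other two velocities. The three new edges are continued independently in the same way.
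\end{definition}

If only backward edges are followed, we obtain a branching process. Its generator, applied to $W=\sum_i(1+|v_i|^2)$, is at most $CW$. So this process does not explode, and backward clusters in $\mathcal T$ are finite on bounded time intervals.

For a pattern $\pi$, let $\sigma_i$ be the time of the last contact of particle $i$. Let $\theta(\pi)$ be the time of the first virtual contact, or $T$ if there is none. For $t\leq\theta(\pi)$, an occurrence \emph{survives until $t$} if the true trajectory of each of its particles $i$ agrees with the prescribed one on $[0,t\wedge\sigma_i]$. Let $\Phi_t^\eps(\pi)$ be $\rho^\eps(\pi)$ times the probability of this event, conditional on the initial data of these particles. It is non-increasing in $t$ and at most $2^k$. We compare it with
\[
\Phi_t(\pi)=\exp\Bigl(-\sum_i\int_0^{t\wedge\sigma_i}\nu(v_i(u))\ud u\Bigr).
\]

\begin{lemma}\label{lem:survival}
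On every bounded set of patterns, $\sup_{t\leq\theta}|\Phi^\eps_t-\Phi_t|\to0$ in $L^1(\Lambda)$.
\end{lemma}

\begin{proof}
\emph{Step 1: an equation for $\Phi$.}
An \emph{extension} $\pi'$ of $\pi$ at a time $u<\theta(\pi)$ is formed as follows. A new particle $j$ has a virtual contact at time $u$ with a particle $i$ of $\pi$ such that $\sigma_i>u$. It is given a finite backward cluster of real contacts in $(0,u)$, each of which, going backward, introduces a further new particle. Thus $\theta(\pi')=u$. The product of the new factors \eqref{eq:outward}, summed over all choices, defines a measure $\Lambda_\pi$ with $\Lambda(\mathrm d\pi')=\Lambda(\mathrm d\pi)\Lambda_\pi(\mathrm d\pi')$.

The factors of the real contacts, multiplied by $\Phi_u(\pi')/\Phi_u(\pi)$, form the law of the backward branching process of $j$. By non-explosion they integrate to one. The virtual contact then gives $\nu(v_i(u))\ud u$. Hence, for $s\leq t\leq\theta(\pi)$,
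\begin{equation}\label{eq:hier}
\Phi_s(\pi)-\Phi_t(\pi)=\int_{s\leq\theta(\pi')<t}\Phi_{\theta(\pi')}(\pi')\,\Lambda_\pi(\mathrm d\pi').
\end{equation}

\emph{Step 2: the same equation for $\Phi^\eps$, with an error.}
Let $\Lambda^K_\pi$ be the restriction of $\Lambda_\pi$ to extensions that add at most $K$ contacts and energy at most $K$. We claim that
\begin{equation}\label{eq:hiereps}
0\leq\Phi^\eps_s(\pi)-\Phi^\eps_t(\pi)-\int_{s\leq\theta(\pi')<t}\Phi^\eps_{\theta(\pi')}(\pi')\,\Lambda^K_\pi(\mathrm d\pi')\leq\mathcal E_K^\eps(\pi),
\end{equation}
where $\mathcal E^\eps_K$ does not depend on $s,t$, and $\limsup_\eps\int_{\mathcal K}\mathcal E^\eps_K\ud\Lambda\leq C_{\mathcal K}p(K)^{1/2}$ for bounded $\mathcal K$.

Suppose that an occurrence survives until $u\in[s,t)$ and no longer. A prescribed real contact at time $u$ would take place in the true motion. So some particle $i$ with $\sigma_i>u$ has an unprescribed collision at time $u$, say with $j$. Consider the true backward cluster of $j$ just before $u$. Suppose first that it forms a tree on particles outside $\pi$, counting $j$ among them. Then it defines an extension that survives until $u$. Conversely, an extension that survives until its virtual contact describes the first failure of $\pi$ and the true backward cluster of the partner. There is therefore at most one such extension. This proves the lower bound.

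For the upper bound, discard the occurrences containing a $K$-bad particle, using Lemma~\ref{lem:patterns}(3). In the remaining failures not counted by the integral, $j$ and its cluster include a particle of $\pi$, or the cluster has a cycle. Take the union of the contacts of $\pi$, the collisions of the cluster, and a virtual contact of $i$ and $j$ at time $u$. The cluster adds no collision to a particle $l$ of $\pi$ before $\sigma_l$. The union is therefore an occurrence of a scheme with a cycle, of bounded size and energy. Lemma~\ref{lem:patterns}(2) completes the proof of \eqref{eq:hiereps}.

\emph{Step 3: induction in time.}
At time $0$ the assertion is Lemma~\ref{lem:patterns}(1). Assume that it holds with the supremum restricted to $t\leq s$. For patterns with $\theta\geq s$, and a constant $\delta=\delta(d)$ chosen below, put
\[
\Psi^\eps=\sup_{s\leq t\leq\theta\wedge(s+\delta)}|\Phi^\eps_t-\Phi_t|,\qquad
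\mathcal A\psi(\pi)=\int_{s\leq\theta(\pi')\leq s+\delta}\psi(\pi')\,\Lambda_\pi(\mathrm d\pi').
\]
Let $\Psi$ be a subsequential weak-$*$ limit of $\Psi^\eps$, taken simultaneously for all $k$. Monotonicity in $t$ gives $\Psi^\eps\leq\max(\Phi_s^\eps,\Phi_s)$, so $\Psi\leq\Phi_s$. Subtract \eqref{eq:hier} from \eqref{eq:hiereps}, integrate the resulting bound for $\Psi^\eps$ over a bounded set, and let first $\eps\to0$ and then $K\to\infty$. This gives $\Psi\leq\mathcal A\Psi$. Hence $\Psi\leq\mathcal A^\ell\Phi_s$ for every $\ell$.

In $\mathcal A^\ell\Phi_s(\pi)$, the parts of the added clusters before time $s$ integrate to one, as in Step~1. There remain $r\geq\ell$ added contacts in $[s,s+\delta]$. Going backward, each attaches a new particle with velocity $v_*$ to an existing one, with weight \eqref{eq:outward}. These contacts determine the order of the extensions, since the virtual contacts are added at decreasing times. Let $\pi$ have $k$ particles and energy $E_0$, and put $E=E_0+\sum|v_*|^2$. For each contact, the sum of the weights $|w\cdot\omega|$ over the existing particles and the two types is at most
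\[
2(k+r)(1+|v_*|)\Bigl(1+\sqrt{E/(k+r)}\Bigr).
\]
The ordered times have volume $\delta^r/r!$. Also $(k+r)^r/r!\leq e^{k+r}$ and $(1+\sqrt{E/(k+r)})^r\leq e^{\sqrt{rE}}\leq e^{r+E/4}$. Integrating against the Maxwellians, we obtain
\[
\mathcal A^\ell\Phi_s(\pi)\leq e^{k+E_0/4}\sum_{r\geq\ell}(C\delta)^r,
\]
where $C$ depends only on $d$. For $C\delta<1$ this shows that $\Psi=0$. Since $\Psi^\eps\geq0$, it converges to zero in $L^1$ on bounded sets. Finitely many steps reach $T$.
\end{proof}

The \emph{$R$-neighbourhood} of a collision is the part of the graph covered by paths of at most $R$ edges from it. It is marked with the durations of its edges and with the normal and the four velocities at each vertex.

\begin{lemma}\label{lem:local}
For every $R$, the law of the $R$-neighbourhood under $\PP^\sharp$ converges in total variation to that of the root of $\mathcal T$ as $\eps\to0$, uniformly in $L\geq1$.
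\end{lemma}

\begin{proof}
It suffices to treat sequences as above. Place the root of $\mathcal T$ at a uniform time in $[T/2,T/2+1]$. Its $R$-neighbourhood lies in $(0,T)$ with a probability that tends to one as $T\to\infty$. On this event, add the backward clusters of all its vertices, down to time $0$. The result is a finite rooted pattern with real contacts only. Let $\mathcal S$ be the set of rooted patterns of this form.

By Definition~\ref{def:tree} and \eqref{eq:outward}, the resulting measure on $\mathcal S$ is $(2/\bar\nu)\Phi_T\Lambda$. Indeed, an edge between two vertices contributes the factor $e^{-\nu(v_e)\tau_e}$, an edge crossing time $0$ contributes the probability of lasting until then, and the other edges are unexplored. The factor $2$ accounts for the two orderings of the pair at the root.

A collision of the gas is the root of at most one occurrence in $\mathcal S$ that survives until $T$. If there is one, the two have the same $R$-neighbourhood. Counting the collisions in $[T/2,T/2+1]$ shows that the law under $\PP^\sharp$ dominates the image of $(2/\nu_\eps)\Phi^\eps_T\Lambda|_{\mathcal S}$. Apply Lemma~\ref{lem:survival} on bounded subsets of $\mathcal S$. Their limiting mass can be made arbitrarily close to one, and the claim follows.
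\end{proof}

\section{Application to the entropy expansion of van Beijeren, Dorfman, Posch and Dellago}\label{sec:appl}

We can now identify the constant in \eqref{eq:main}. Let $\ET$ denote expectation for the Boltzmann tree. Let $(w,\omega)$ be the data of its root and $\tau$ the duration of one edge at the root. For an operator on $\ell^2(\mathcal T;\R^{d+1})$, the index $oo$ denotes its diagonal block at the root. Put
\[
\mathcal D_m=\ET\tr\bigl(\log(m+H_m)\bigr)_{oo}.
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$. The limit $\mathcal D=\lim_{m\to0}\mathcal D_m$ exists and is finite. With
\begin{equation}\label{eq:B}
B_d=\mathcal D+2d\,\ET\log\tau+(d-3)\,\ET\log|w\cdot\omega|,
\end{equation}
we have
\[
\lim_{\eps\to0}\ \sup\ \Bigl|\frac{2h}{N\bar\nu}-(d-1)|\log\eps|-B_d\Bigr|=0,
\]
where the supremum is over all $N\in\mathbb N$ and $L\geq1$ with $N\eps^{d-1}=L^d$.
\end{theorem}

For a quantity $X$ defined on the graph on $[0,t]$, write $\langle X\rangle_t=\EE X/\EE n$, where $\EE n=N\nu_\eps t/2$. The limit $t\to\infty$ is always taken at fixed $N$ and $\eps$. By stationarity, the averages of the sums over vertices and edges below converge to the corresponding $\PP^\sharp$-expectations, with two edges for each vertex. The at most $N$ edges cut at time $0$ contribute $o(t)$ to these sums in expectation: their velocities are Maxwellian, their durations are at most $t$, and on average at most $CNs$ of them are shorter than $s$.

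The only non-local term in \eqref{eq:hill} is $\det H$.

\begin{proposition}\label{prop:H}
The limit $\mathcal D$ exists, $|\mathcal D-\mathcal D_m|\leq C\sqrt m\,|\log m|$ for $m\leq1/2$, and
\[
\lim_{\eps\to0}\ \sup_{L\geq1}\ \limsup_{t\to\infty}\bigl|\langle\log\det H\rangle_t-\mathcal D\bigr|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:growth}, $2h/(N\nu_\eps)$ is the limit of
\[
\langle\log\det(I+\eps^{-1}\Gamma)\rangle_t=(d-1)|\log\eps|+\langle\log\det\Gamma\rangle_t+\langle\log\det(I+\eps\Gamma^{-1})\rangle_t .
\]
The dispersive estimate \eqref{eq:gain} and the inequality $\log(1+x)\leq Cx^{1/3}$ give
\[
0\leq\log\det(I+\eps\Gamma^{-1})\leq C\eps^{1/3}\sum_c\bigl(|w_c\cdot\omega_c|^{-2/3}+(\tau^{\min}_c)^{-2/3}\bigr).
\]
By Lemma~\ref{lem:basic} and \eqref{eq:short}, the average of this term is $O(\eps^{1/3})$. By \eqref{eq:hill},
\[
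\log\det\Gamma=\log\det H+d\sum_e\log\tau_e+(d-3)\sum_c\log|w_c\cdot\omega_c| .
\]
The variables $\log\tau_e$ and $\log|w_c\cdot\omega_c|$ are uniformly integrable under $\PP^\sharp$, again by Lemma~\ref{lem:basic} and \eqref{eq:short}. Lemma~\ref{lem:local} therefore gives the limits of their means. Together with Proposition~\ref{prop:H}, this yields \eqref{eq:B}. Replacing $\nu_\eps$ by $\bar\nu$ costs $O(\eps|\log\eps|)$.
\end{proof}

\begin{remark}
Let $\tau_1,\tau_2$ be the durations of the incoming edges at the root. The constant lies between two elementary integrals:
\[
\ET\log\bigl(|w|^2(\tau_1+\tau_2)^{d-1}\bigr)\leq B_d-(d-3)\ET\log|w\cdot\omega|\leq\ET\log\det H_{oo}+2d\,\ET\log\tau .
\]
For the lower bound, the increments of $Y$ on the two incoming edges are independent of the earlier observations. So $A_c\Sigma A_c^T\geq(\tau_1+\tau_2)|w\cdot\omega|\Pi\Pi^T$ in \eqref{eq:product}, and $\Pi\Pi^T$ has determinant $|w|^2/(w\cdot\omega)^2$ on $\omega^\perp$. The upper bound follows from $\det H\leq\prod_c\det H_{cc}$. Both pass to the limit as in the proof above. The lower bound is the value obtained by neglecting all memory beyond the last two flights.
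\end{remark}

\begin{remark}
Scaling all velocities multiplies the exponents and the collision rate by the same factor, and adding a common velocity changes neither. The entropy per collision is therefore the same in the microcanonical ensemble. Since the theorem is uniform in $N$, both the upper and the lower limit of $h/N$ as $N\to\infty$ satisfy \eqref{eq:main}. We do not prove that these two limits agree at fixed $\eps$, and our argument gives no rate for the error $o(1)$.
\end{remark}

We turn to Proposition~\ref{prop:H}. Local convergence alone does not control a determinant, because a few very small eigenvalues could contribute to it. The next lemma excludes this, uniformly in the volume.

\begin{lemma}\label{lem:mass}
For $m\leq1/2$,
\[
\limsup_{t\to\infty}\bigl\langle|\log\det H-\log\det(m+H_m)|\bigr\rangle_t\leq C\sqrt m\,|\log m| .
\]
\end{lemma}

\begin{proof}
We compare both terms with $\log\det(m+H)$. Restoring the omitted edges one at a time gives
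\[
0\leq\log\det(m+H)-\log\det(m+H_m)\leq d\sum_{g_e>1/m}\log(1+2g_e^2).
\]
By \eqref{eq:short} and the Gaussian tails of the velocities, $\PP^\sharp(g_e>u)\leq Cu^{-3/4}$. The average of the right-hand side is thus $O(m^{3/4}|\log m|)$.

Next we bound the non-negative difference $\log\det(m+H)-\log\det H=\log\det(I+mH^{-1})$. Write \eqref{eq:coord} with $b=0$ as $y=J\xi$. Solving for $\alpha_c$ and $a_c$ gives
\[
|\xi_c|^2\leq\kappa_c|y_c|^2,\qquad\kappa_c=C(1+|v_i|^2+|v_j|^2)(1+|w_c|^{-2}).
\]
In other words $I\leq J^T\kappa J$, with $\kappa=\bigoplus_c\kappa_cI_{2d}$. The flux contains a factor $|w|$ and $d\geq2$, so $\EE^\sharp\kappa_c\leq C$. By the proof of Lemma~\ref{lem:det}, $JH^{-1}J^T$ is the covariance of $y$ conditional on $b=0$. It is therefore at most $\operatorname{Cov}(y)$, and
\[
\det(I+mH^{-1})\leq\det\bigl(I+m\kappa^{1/2}JH^{-1}J^T\kappa^{1/2}\bigr)\leq\det\bigl(I+m\kappa^{1/2}\operatorname{Cov}(y)\kappa^{1/2}\bigr).
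\]
The last matrix is the covariance of the variables $\sqrt{m\kappa_c}\,y_c+\zeta_c$, with independent standard Gaussian vectors $\zeta_c\in\R^{2d}$.

Let $S=m^{-1/2}$. Enlarge this family by the variables $Y(lS)+\zeta_l'$ for $1\leq l\leq t/S$, with further independent standard Gaussian vectors $\zeta'_l\in\R^{dN}$. The determinant does not decrease, because the new variables have conditional covariance at least $I$. Now compute it by conditioning in chronological order. Given $Y(lS)+\zeta'_l$, the covariance of $Y(lS)$ is at most $I$. Since the $R_c$ are orthogonal, the conditional covariance of $Y$ is at most $(1+S)I$ until time $(l+1)S$. The same bound holds on $[0,S]$. Hence
\[
\log\det(I+mH^{-1})\leq dN\,\frac tS\log(2+S)+2d\,m(1+S)\sum_c\kappa_c .
\]
Taking expectations and dividing by $N\nu_\eps t/2$ gives $O(\sqrt m\,|\log m|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:H}]
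Fix $m$. For a polynomial $f$, the number $\tr f(H_m)_{cc}$ is a bounded function of a neighbourhood of $c$ of fixed radius. The restriction to $[0,t]$ affects only $O_f(N)$ of these numbers. By stationarity and Lemma~\ref{lem:local},
\[
\lim_{t\to\infty}\langle\tr f(H_m)\rangle_t\longrightarrow\ET\tr f(H_m)_{oo}\qquad\text{as }\eps\to0,
\]
uniformly in $L$. All these operators have spectrum in $[0,8/m]$, where $\log(m+\cdot)$ is a uniform limit of polynomials. Hence $\lim_t\langle\log\det(m+H_m)\rangle_t\to\mathcal D_m$, uniformly in $L$. Lemma~\ref{lem:mass} now gives
\[
\limsup_{\eps\to0}\ \sup_{L\geq1}\ \limsup_{t\to\infty}\bigl|\langle\log\det H\rangle_t-\mathcal D_m\bigr|\leq C\sqrt m\,|\log m| .
\]
Comparing two values of $m$ shows that $\mathcal D_m$ is Cauchy as $m\to0$, with the stated error. Letting $m\to0$ proves the proposition, and with it Theorem~\ref{thm:main}.
\end{proof}

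\end{document}
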